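\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\VCSP}{\mathrm{VCSP}}
\newcommand{\Opt}{\mathrm{Opt}}

\title{A Theory for Tropical Matchcircuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tropical matchgate is a cost function that satisfies the min-plus form of the matchgate identities. Such a function need not come from a graph or from a Pfaffian. We show that every circuit of tropical matchgates can nevertheless be minimized in polynomial time, and that adding any other gate of fixed parity makes the problem NP-hard. This extends the theorem of Kazda, Kolmogorov and Rol\'inek on even $\Delta$-matroids from feasibility to optimization. We then settle the case left open by Fulla and \v{Z}ivn\'y in the classification of planar Boolean valued constraint satisfaction problems: tropical matchgates account for every such problem that is made tractable by planarity.
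\end{abstract}

\section{Introduction}

Valiant \cite{val02,val08} built matchcircuits and holographic algorithms on the identities satisfied by Pfaffians. These identities characterize matchgates \cite{CCL,CG}. Li and Xia \cite{LX} used this to prove that every matchgate decomposes into gates on at most two bits, as a step towards determining the exact power of matchcircuits. For Boolean counting problems there is now a sharp answer. Cai and Fu \cite{CF} proved that matchgates explain every Boolean \#CSP that is hard in general and tractable in the plane.

The present paper answers the corresponding question for optimization, where sums and products are replaced by minima and sums. The matchgate identities then become an exchange inequality, whose solutions are the valuated $\Delta$-matroids of Dress and Wenzel \cite{DW}. We call them tropical matchgates. They form a larger class than the one obtained from matchgates. Some of arity six are not realized by perfect matchings in any graph \cite{KKR}, and the bases of the V\'amos matroid are not the support of a Pfaffian signature over any field. So there is no Pfaffian to evaluate, and no gadget reduction to weighted matching.

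Polynomial algorithms were known for several kinds of circuits: weighted matching \cite{Edm}, valuated matroid intersection \cite{Mur96}, weighted linear matroid parity \cite{IK}, and degree-constrained subgraphs \cite{Kob}. The closest result is that of Kazda, Kolmogorov and Rol\'inek \cite{KKR}, who handle all tropical matchgates with values in $\{0,\infty\}$. Together with work of Dvo\v{r}\'ak and Kupec \cite{DK}, this classifies the planar Boolean decision problems. For optimization, Fulla and \v{Z}ivn\'y \cite{FZ} showed that planarity can help only when all cost functions are invariant under complementation. That case contains planar maximum cut \cite{Had}, and to our knowledge it has remained open.

We give a polynomial time algorithm for arbitrary circuits of tropical matchgates with arbitrary rational costs, and we show that the class cannot be enlarged by any gate of fixed parity. Furthermore, we prove the optimization counterpart of the theorem of Cai and Fu, which completes the classification of planar Boolean valued CSPs.

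Section \ref{sec:def} contains the definitions and the known results that we use. Section \ref{sec:res} states the theorems and outlines the proofs. The algorithm is in section \ref{sec:alg}. The hardness results and the planar classification are in section \ref{sec:hard}.

\section{Definitions}\label{sec:def}

\subsection{Tropical matchgate}

A {\it gate} on a finite set $H$ is a function $f:2^H\to\mathbb{Q}\cup\{\infty\}$. We say that $X$ is {\it finite} if $f(X)<\infty$.

\begin{definition}
A gate $f$ is a {\it tropical matchgate} if for all $X,Y\subseteq H$ and all $i\in X\sd Y$,
\begin{equation}\label{eq:exc}
f(X)+f(Y)\ \ge\ \min_{j\in (X\sd Y)\setminus\{i\}}\ \big[f(X\sd\{i,j\})+f(Y\sd\{i,j\})\big].
\end{equation}
The minimum of the empty set is $\infty$. We refer to a use of (\ref{eq:exc}) as an {\it exchange on $(X,Y)$ at $i$}.
\end{definition}

The signature $F$ of a matchgate without omittable nodes satisfies
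$F(X)F(Y)=\sum_j\pm F(X\sd\{i,j\})F(Y\sd\{i,j\})$, with $j$ as in (\ref{eq:exc}). If the weights are polynomials in $t$, the order of vanishing of $F$ at $t=0$ therefore satisfies (\ref{eq:exc}).

Repeated exchanges show that all finite sets of a tropical matchgate have the same parity. Adding a linear function $\sum_{h\in X}q_h$ preserves (\ref{eq:exc}). A {\it parity gate}, which is $0$ on all sets of one parity and $\infty$ on the others, is a tropical matchgate. So is the gate that is $0$ on singletons and $\infty$ elsewhere.

\subsection{Tropical matchcircuit}

A {\it circuit} is a multigraph with a gate $f_v$ on the set $H_v$ of half-edges at each node $v$. The two halves $h,\bar h$ of an edge are {\it mates}. We also allow dangling half-edges, which have no mate. The cost of a set $x$ of half-edges is
\[
c(x)=\sum_v f_v(x\cap H_v).
\]
An edge is a {\it defect} of $x$ if exactly one of its halves is in $x$. A {\it solution} is a set of finite cost without defects. Dangling half-edges are unconstrained, and play the role of Valiant's omittable nodes. A {\it tropical matchcircuit} is a circuit of tropical matchgates. There are no signs, so we do not require planarity.

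\subsection{Properties of tropical matchgates}

The following is the $\{0,1\}$ case of the composition theorem for M-convex functions on constant-parity jump systems.

\begin{thm}[\cite{KMT}]\label{thm:comp}
If $f_1,f_2$ are tropical matchgates on $H_1,H_2$, then so is the gate on $H_1\sd H_2$ given by
\[
X\mapsto\min_{Y\subseteq H_1\cap H_2}\big[f_1((X\cap H_1)\cup Y)+f_2((X\cap H_2)\cup Y)\big].
\]
\end{thm}

Adding the nodes one at a time, we see that in a loopless tropical matchcircuit the least cost of a solution, as a function of its dangling half-edges, is a tropical matchgate.

A set system is an {\it even $\Delta$-matroid} if for any two members $X,Y$ and any $i\in X\sd Y$, some $X\sd\{i,j\}$ with $j\in (X\sd Y)\setminus\{i\}$ is a member.

\begin{thm}[\cite{Wen}]\label{thm:wenzel}
A gate with values in $\{0,\infty\}$ is a tropical matchgate if and only if its finite sets form an even $\Delta$-matroid.
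\end{thm}

\subsection{Planar valued CSP}

A {\it language} $\Gamma$ is a finite set of functions $\gamma:\{0,1\}^r\to\mathbb{Q}\cup\{\infty\}$, of various arities $r$. The problem $\VCSP(\Gamma)$ is to minimize a sum of constraints $w\cdot\gamma(s_1,\ldots,s_r)$, where $\gamma\in\Gamma$, the $s_i$ are Boolean variables, $w\ge0$ is rational, and $0\cdot\infty=\infty$. In {\it planar} $\VCSP(\Gamma)$, the incidence multigraph of variables and constraints is drawn in the plane, and each constraint meets its arguments in clockwise order.

Cohen, Cooper, Jeavons and Krokhin \cite{CCJK} list eight classes of languages such that $\VCSP(\Gamma)$ is in P if $\Gamma$ lies in one of them, and NP-hard otherwise. We call $\Gamma$ {\it tractable} in the first case. One of the classes consists of the languages in which the all-zero tuple minimizes every function.

We call $\gamma$ {\it self-complementary} if its value does not change when all arguments are negated. For $s\in\{0,1\}^r$ let $ds=\{i: s_i\ne s_{i+1}\}$, with indices modulo $r$. For self-complementary $\gamma$, the gate $d\gamma$ is defined by $d\gamma(ds)=\gamma(s)$, and is $\infty$ on odd sets. A language is self-complementary if all its members are.

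\begin{thm}\label{thm:known}
Suppose that $\Gamma$ is not tractable. Then planar $\VCSP(\Gamma)$ is NP-hard in each of the following cases.
\begin{enumerate}
\item[(1)] {\rm \cite{FZ}} $\Gamma$ is not self-complementary.
\item[(2)] {\rm \cite{DK}} $\Gamma$ is self-complementary, has values in $\{0,\infty\}$, and the finite sets of some $d\gamma$ do not form an even $\Delta$-matroid.
\end{enumerate}
\end{thm}

\section{The results and overview of the proofs}\label{sec:res}

\begin{thm}\label{thm:alg}
Given a tropical matchcircuit, in which each gate is specified by the list of its finite sets and their costs, one can find a solution of least cost, or decide that there is no solution, in deterministic polynomial time.
\end{thm}

The arities are unbounded and the costs are written in binary. The lists cannot be replaced by oracles, because of the lower bound for matroid parity \cite{JK}. The algorithm is not claimed to be strongly polynomial.

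\begin{thm}\label{thm:max}
Let $f$ be a gate whose finite sets all have the same parity. If $f$ is not a tropical matchgate, then it is NP-hard to minimize circuits built from $f$ and tropical matchgates of arity at most three.
\end{thm}

\begin{thm}\label{thm:planar}
For every language $\Gamma$, planar $\VCSP(\Gamma)$ is solvable in polynomial time if
\begin{enumerate}
\item[(1)] $\Gamma$ is tractable, or
\item[(2)] $\Gamma$ is self-complementary and $d\gamma$ is a tropical matchgate for every $\gamma\in\Gamma$.
\end{enumerate}
Otherwise it is NP-hard.
\end{thm}

For example, a self-complementary function of arity at most three always satisfies (2). One of arity four does so exactly when the least of
\[
\gamma(0000)+\gamma(0101),\quad\gamma(0001)+\gamma(0100),\quad\gamma(0010)+\gamma(1000),\quad\gamma(0011)+\gamma(0110)
\]
is attained at least twice.

The main work is theorem \ref{thm:alg}. We study sets with exactly one defect, and keep a candidate optimum for each position of the defect. The proof has three steps.

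\medskip
\noindent{\bf Step 1.} If the candidates are optimal, they reveal a closed trail around which the defect can travel while remaining optimal. We call it a blossom.

\medskip
\noindent{\bf Step 2.} We put prices on the edges of the blossom and drop their consistency constraints, keeping only one parity constraint. The result is a tropical matchcircuit with fewer cycles. It is always a relaxation, and for a true blossom it has the same optimal values. Repeating this until a tree remains gives a test for optimality of the candidates.

\medskip
\noindent{\bf Step 3.} We start from costs for which the optima are known, and move gradually to the given costs. The test finds the first point at which a candidate ceases to be optimal. The ternary digits of that point spell out the required change.

\medskip
The algorithm never has to lift a solution through a blossom. Step 2 can therefore use theorem \ref{thm:comp} purely as an existence statement.

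Blossoms are due to Edmonds \cite{Edm}, and step 2 is a relaxed and priced variant of the contraction in \cite{KKR}. For ordinary matchings, Cygan, Gabow and Sankowski \cite{CGS} recover the blossoms from the weights of optimal near-perfect matchings, as in step 1. The passage from testing optimality to optimizing follows a general idea studied by Schulz \cite{Sch}.

\section{Minimizing tropical matchcircuits}\label{sec:alg}

In this section we prove theorem \ref{thm:alg}. Some costs will contain formal positive infinitesimals, ordered lexicographically. Theorem \ref{thm:comp} remains true for such costs, since sufficiently small rationals can be substituted without changing any of the finitely many comparisons involved.

\subsection{Normal circuits}

A tropical matchcircuit is {\it normal} if
\begin{itemize}
\item it is connected and has no loops or dangling half-edges,
\item each $f_v$ is finite on {\it all} the sets of one parity $p_v$, and
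\item $\sum_v p_v$ is odd.
\end{itemize}
In a normal circuit, a {\it labelling} is a set of half-edges of finite cost. Every labelling has an odd number of defects. Conversely, every odd set of edges is the defect set of a labelling, and in a tree this labelling is unique. These are the usual facts about subgraphs with prescribed degree parities.

A {\it near-solution} is a labelling with exactly one defect. Its {\it type} is the half of the defect that it contains. An edge on a cycle carries near-solutions of both types, as we may flip all half-edges of the cycle. A bridge carries only one type, as we see by counting modulo $2$ on one side of it.

A near-solution is {\it optimal} if it has the least cost among those of its type. We write $\pi(h)$ for the optimal cost of type $h$. The {\it height} of an edge $\{h,\bar h\}$ on a cycle is $\pi(h)+\pi(\bar h)$.

\begin{lem}\label{lem:normal}
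The problem in theorem \ref{thm:alg} reduces in polynomial time to finding an optimal near-solution of a given type in a normal circuit with integer costs. Each gate of this circuit is a listed gate composed with a circuit of parity gates with linear costs.
\end{lem}

\begin{proof}
Clear the denominators. Join all dangling half-edges to a new parity gate, realized by a path of ternary ones, and try both parities. Subdivide each loop by a binary even parity gate, and treat the components separately. If some gate has no finite set, or the parities of the gates have odd sum, then there is no solution.

Otherwise give one node an extra half-edge, and make its gate infinite on the sets containing that half-edge. Let its mate $h^*$ belong to a new leaf, whose gate is $0$ on $\{h^*\}$ and $\infty$ on $\emptyset$. The parities now have odd sum, and the old solutions correspond to the sets of finite cost whose only defect has type $h^*$.

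Let $M-1$ be the sum, over all gates, of the difference between the largest and the smallest finite value. Replace each gate $f$ by
\[
f^M(X)=\min\{f(Y)+M|X\sd Y| : |X\sd Y|\mbox{ is even}\}.
\]
To obtain $f^M$ by composition, attach a ternary even parity gate to each half-edge of $f$, and join one edge of each of these, at cost $M$, to a further even parity gate. So $f^M$ is a tropical matchgate, and the new circuit is normal.

The gate $f^M$ agrees with $f$ on the finite sets of $f$, and is at least $\min f+2M$ elsewhere. Hence an optimal near-solution of type $h^*$ gives a solution of least cost whenever there is a solution.
\end{proof}

\subsection{Blossoms}

Throughout this subsection the circuit is normal, is not a tree, and has a unique optimal near-solution of each type that occurs. Let $e_0$ be an edge of least height $\omega$, and let $x_0,y_0$ be its two optimal near-solutions. The set $x_0\sd y_0$ is a union of whole edges. We call this set of edges the {\it blossom} $B$, and write $H_B=x_0\sd y_0$.

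\begin{lem}\label{lem:blossom}
The blossom is a closed trail $e_0,\ldots,e_{\ell-1}$ with $\ell\ge2$. Its half-edges can be numbered $k_1,\ldots,k_{2\ell}$, periodically, so that $e_j=\{k_{2j},k_{2j+1}\}$, the half-edges $k_{2j+1}$ and $k_{2j+2}$ are at the same node, and the sets
\[
x_{j+1}=x_j\sd\{k_{2j+1},k_{2j+2}\},\qquad j\in\mathbb{Z}_{2\ell},
\]
are the optimal near-solutions of the $2\ell$ types on $B$. The defect of $x_j$ is $e_j$, and every edge of $B$ has height $\omega$.
\end{lem}

\begin{proof}
Let $k_1$ be a half of $e_0$. Suppose that we have near-solutions $x_j,y_j$ with $x_j\sd y_j=H_B$, of opposite types on an edge $e_j$ and of total cost at most $\omega$, and a half $k_{2j+1}$ of $e_j$. Since $\omega$ is the least height, the total cost equals $\omega$ and both are optimal.

Apply an exchange at $k_{2j+1}$, in the gate of its node. It gives $k_{2j+2}\in H_B$ at the same node. This half-edge lies on an edge $e_{j+1}\neq e_j$, because there are no loops. Flip both half-edges in $x_j$ and in $y_j$. This repairs $e_j$, creates defects of opposite types on $e_{j+1}$, and does not increase the total cost. Call the results $x_{j+1},y_{j+1}$, let $k_{2j+3}$ be the mate of $k_{2j+2}$, and continue.

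Let $s$ be the first index with $e_s=e_t$ for some $t<s$. Between $x_t$ and $x_s$, each of the edges $e_{t+1},\ldots,e_{s-1}$ is flipped exactly once, and there is at least one such edge. So $x_s\ne x_t$. Both are optimal and have the same defect, so uniqueness gives $x_s=y_t$. Therefore $B=\{e_t,\ldots,e_{s-1}\}$, and $k_{2s}$ is the mate of $k_{2t+1}$. Since $e_0\in B$, we have $t=0$. Put $\ell=s$ and $x_{j+\ell}=y_j$.
\end{proof}

Adding $q$ to the cost of a half-edge and $-q$ to the cost of its mate affects only the labellings with a defect on that edge. It does not change which near-solutions are optimal. We {\it balance} $B$ by adding $(\pi(\bar h)-\pi(h))/2$ to the cost of each $h\in H_B$. After this, every $x_j$ has cost $\mu=\omega/2$.

The key point is that further defects on a balanced blossom never help.

\begin{lem}\label{lem:exact}
Suppose that $B$ is balanced, and let $u$ be a labelling.
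\begin{enumerate}
\item[(a)] If all defects of $u$ are in $B$, then $c(u)\ge\mu$.
\item[(b)] If $u$ has exactly one defect outside $B$, and $\tau$ is the half of it in $u$, then $c(u)\ge\pi(\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (a) and then (b) by the same argument. Put $A=H_B$ for (a), and $A=H_B\cup\{\tau,\bar\tau\}$ for (b). Cut the edges in $A$ into dangling halves. For $\beta\subseteq A$, let $\Phi(\beta)$ be the least cost of a labelling that meets $A$ in $\beta$ and has no defect on the uncut edges. By theorem \ref{thm:comp}, $\Phi$ is a tropical matchgate.

Among the labellings satisfying the hypothesis, take $u$ of least cost, and subject to this with fewest defects. It suffices to bound the cost of this $u$. If it has one defect, there is nothing to prove.

Otherwise $u$ has at least two defects in $B$. Choose $j\in\mathbb{Z}_{2\ell}$ so that $u$ and $x_j$ have defects of opposite types on $e_j$. Let $\delta\ge1$ be least such that $e_{j+\delta}$ is a defect of $u$, so that $\delta<\ell$. Among all permitted choices of $u$ and $j$, take one with $\delta$ least.

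Put $k=k_{2j+1}$, and apply an exchange for $\Phi$ on $(u\cap A,x_j\cap A)$ at $k$. We obtain $k'\in(u\sd x_j)\cap A$ with $k'\ne k$, and labellings $u',z$ with no defects on the uncut edges, such that
\[
u'\cap A=(u\cap A)\sd\{k,k'\},\qquad z\cap A=(x_j\cap A)\sd\{k,k'\},\qquad c(u')+c(z)\le c(u)+\mu .
\]
The labelling $z$ is a near-solution, and its defect is the edge of $k'$.

\medskip
\noindent{\bf Case 1.} $k'\in\{\tau,\bar\tau\}$.

This occurs only in (b). Here $z$ has type $\tau$, and all defects of $u'$ are in $B$. By (a) we have $c(u')\ge\mu$. Hence $\pi(\tau)\le c(z)\le c(u)$, as required.

\medskip
\noindent{\bf Case 2.} $k'\in H_B$.

Here $c(z)\ge\mu$, and $u'$ satisfies the same hypothesis as $u$. The choice of $u$ forces $c(u')=c(u)$ and $c(z)=\mu$. So $z$ is optimal, and $z=x_i$ for some $i$.

By lemma \ref{lem:blossom}, $|x_i\sd x_j|$ is twice the distance from $i$ to $j$ in $\mathbb{Z}_{2\ell}$. Since $x_i\sd x_j=\{k,k'\}$ and $k=k_{2j+1}$, we get $i=j+1$. Thus $k'$ lies on $e_{j+1}$.

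If $\delta=1$, then both $e_j$ and $e_{j+1}$ are repaired in $u'$, which has fewer defects than $u$. If $\delta>1$, then $u'$ has as many defects as $u$, and its defect on $e_{j+1}$ is opposite to that of $x_{j+1}$. The pair $(u',j+1)$ then has a smaller $\delta$. Both are contradictions, so case 2 does not occur.
\end{proof}

\subsection{The optimality test}

Let $I$ be a normal circuit, and let $B$ be any connected nonempty set of edges in which all degrees are even. Write $H_B$ for its half-edges and $V_B$ for its nodes. We define the {\it opening} $I'$ of $I$ along $B$.

Take a spanning tree of $B$, and attach a new leaf to one of its leaves by an edge $g_0$. Call the resulting tree $T$. Delete the edges of $B$ from $I$, and insert the edges of $T$ as new edges. The gate of the new leaf is $0$ on $\emptyset$ and $\infty$ otherwise. For $v\in V_B$ put
\[
f'_v(\alpha\cup\sigma)=\min\{f_v(\alpha\cup\beta):\ \beta\subseteq H_v\cap H_B,\ |\beta|\equiv|\sigma|\!\!\pmod 2\},
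\]
where $\alpha\subseteq H_v\setminus H_B$, and $\sigma$ is a set of half-edges of $T$ at $v$. The other gates are unchanged.

The gate $f'_v$ is the composition of $f_v$ with a parity gate, so $I'$ is normal. Neither the number of edges nor any arity increases. The cycle rank $|E|-|V|+1$ decreases by $|B|-|V_B|+1\ge1$.

For a labelling $u$ of $I$ or of $I'$, let $u^\circ$ be its part outside $B$ or $T$, respectively. The minimizations at different nodes are independent, so the cost function $c'$ of $I'$ satisfies
\begin{equation}\label{eq:open}
c'(u')=\min\{c(u):\ u\mbox{ is a labelling of }I,\ u^\circ=u'^{\,\circ}\}.
\end{equation}

Since $T$ is a tree, a labelling of $I'$ is determined by its outside part and its defects in $T$. So a near-solution $z$ of $I$ has the following {\it images} in $I'$.
\begin{itemize}
\item If the defect of $z$ is outside $B$, there is a unique near-solution $\hat z$ with $\hat z^\circ=z^\circ$. It has the same type as $z$.
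\item If the defect of $z$ is in $B$, then for each edge $g$ of $T$ there is a unique near-solution $\hat z_g$ with outside part $z^\circ$ and defect $g$.
\end{itemize}
By (\ref{eq:open}), every image of $z$ has cost at most $c(z)$.

A {\it move} from a near-solution flips one half of its defect and one other half-edge at the same node. The result is again a near-solution.

The test takes a normal circuit $I$ with edge set $E$, and a family $W$ of near-solutions such that every edge is the defect of some member. If $I$ is a tree, it accepts. Otherwise it runs the following four phases.

\medskip
\noindent{\bf Phase 1.} Add a new infinitesimal $\varepsilon_h$ to the cost of each half-edge $h$. These are independent, and smaller than all infinitesimals already present.

\medskip
\noindent{\bf Phase 2.} Store for each type $h$ the cheapest near-solution $x^h$ seen so far, starting from $W$. For $2|E|$ rounds, try every move from every stored near-solution.

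\medskip
\noindent{\bf Phase 3.} Among the edges with both types stored, choose $\{h,\bar h\}$ minimizing $c(x^h)+c(x^{\bar h})$. Put $x=x^h$, and let $B$ consist of the edges in $x^h\sd x^{\bar h}$. All degrees in $B$ are even. Reject if no edge could be chosen, if $B$ is disconnected, or if some type on $B$ is not stored. Otherwise add $(c(x^{\bar k})-c(x^k))/2$ to the cost of each $k\in H_B$, simultaneously. From now on $c$ denotes the new cost.

\medskip
\noindent{\bf Phase 4.} Form the opening $I'$ along $B$. Let $W'$ consist of the images $\hat w$ of the members of $W$ with defect outside $B$, and the images $\hat x_g$ for all edges $g$ of $T$. Reject unless every $w\in W$ satisfies
\begin{equation}\label{eq:check}
c(w)=\begin{cases}c'(\hat w)&\mbox{if the defect of $w$ is outside $B$,}\\ c'(\hat x_{g_0})&\mbox{if it is in $B$.}\end{cases}
\end{equation}
Then run the test on $(I',W')$.

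\begin{lem}\label{lem:test}
\begin{enumerate}
\item[(i)] If the test accepts, then every member of $W$ is optimal.
\item[(ii)] If every member of $W$ is the unique optimal near-solution of its type, then the test accepts.
\item[(iii)] The test runs in polynomial time on the circuits of lemma \ref{lem:normal}, also after rescaling them and adding rational linear costs.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (i) and (ii) by induction on the cycle rank. In a tree each edge is the defect of exactly one near-solution, so both statements hold.

For (i). The members of $W'$ are optimal in $I'$ by induction. Let $w\in W$, and let $z$ have the same type as $w$. If the defect is outside $B$, then
\[
c(z)\ge c'(\hat z)\ge c'(\hat w)=c(w).
\]
If it is in $B$, then $\hat z_{g_0}$ and $\hat x_{g_0}$ have the same type, because $g_0$ is a bridge. Hence
\[
c(z)\ge c'(\hat z_{g_0})\ge c'(\hat x_{g_0})=c(w).
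\]
So $w$ is optimal for the modified costs. Phase 3 does not affect optimality, and phase 1 only breaks ties. Thus $w$ is optimal for the original costs.

For (ii). After phase 1, distinct labellings have distinct costs and the members of $W$ are still optimal. Consider any edge of least height $\omega$ and its blossom. The family $W$ contains one of the near-solutions $x_j$ of lemma \ref{lem:blossom}. Each $x_{i+1}$ is one move from $x_i$, so phase 2 stores all of them.

A stored cost is never less than the optimal cost. Hence phase 3 chooses an edge of height $\omega$, the set $B$ is its blossom, and this blossom is balanced correctly.

By (\ref{eq:open}) and lemma \ref{lem:exact}, a near-solution of $I'$ costs at least $\mu$ if its defect is in $T$, and at least $\pi(\tau)$ if its type $\tau$ is outside $T$. The members of $W'$ attain these bounds, since an image costs no more than its source. So they are optimal, and (\ref{eq:check}) holds.

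It remains to see that they are the unique optima. The near-solutions $x_j$ all agree outside $B$, so the prices added in phase 3 contain no $\varepsilon_h$ with $h\notin H_B$. For such $h$, the coefficient of $\varepsilon_h$ in $c'(u')$ is therefore $1$ if $h\in u'$ and $0$ otherwise. Two near-solutions of $I'$ with equal cost thus have the same outside part. If they also have the same def\/ect, they coincide. By induction the test accepts $(I',W')$.

For (iii). There are at most $|E|$ recursive calls, and each evaluates polynomially many gate values. In each call the coefficients of the costs grow by at most a polynomial factor, and their common denominator at most doubles. There are $O(|E|^2)$ infinitesimals in all. They can therefore be replaced by rationals of polynomial length without changing any comparison.

Every gate that occurs is a listed gate composed with a circuit of polynomially many parity gates with linear costs, since an opening attaches one more parity gate. To evaluate it, run through the list. For each entry, what remains is to find a subgraph of least cost with prescribed degree parities, which takes polynomial time \cite{EJ}. For bounded arity one may simply tabulate the gates.
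\end{proof}

\subsection{Proof of theorem \ref{thm:alg}}

\begin{proof}
By lemma \ref{lem:normal}, it suffices to find an optimal near-solution of every type in a normal circuit with integer cost function $c$. Number the half-edges $0,\ldots,N-1$, and put $K=3^N$. For a vector $\lambda$ define
\[
c_\lambda(x)=Kc(x)+\sum_{h\in x}(3^h+\lambda_h).
\]
This is the cost function of a normal circuit on the same graph. Since $\sum_h3^h<K$, a near-solution that is optimal for $c_0$ is optimal for $c$. We maintain a vector $\lambda$ and a family $W$ containing a $c_\lambda$-optimal near-solution of every type that occurs.

Every residue modulo $K$ has a unique expression $\sum_h a_h3^h$ with $a_h\in\{-1,0,1\}$. So distinct labellings have distinct costs whenever all $\lambda_h$ are multiples of $K$. The same is true if one of the $\lambda_h$ is instead in $\mathbb{Z}+\frac12$. At all such $\lambda$, lemma \ref{lem:test} decides whether every member of $W$ is optimal.

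Initially let $\lambda_h=KL2^h$, where $L$ is an integer of polynomial length exceeding $1+|c(x)-c(y)|$ for all labellings $x,y$. An optimal near-solution then minimizes $\sum_{h\in x}2^h$ within its type. The near-solutions of one type form an affine space over $\mathbb{F}_2$, so the initial $W$ is found by Gaussian elimination.

We lower the coordinates of $\lambda$ to $0$ one at a time. Let $t=\lambda_k$ be the coordinate being lowered. The cost difference of two labellings is an integer plus $0$, $t$ or $-t$. So the values of $t$ for which all of $W$ is optimal form a closed interval, whose finite endpoints are integers. The current value is an interior point, because there are no ties at it.

If the interval contains $0$, we set $\lambda_k=0$ and go to the next coordinate. Otherwise, binary search over $\mathbb{Z}+\frac12$ finds its lower endpoint $t^*\geq 1$.

Suppose that $x\in W$ is not optimal at $t^*-\frac12$, and let $z$ be the optimum of its type there. Then $k\in z\setminus x$, and $x$ and $z$ have equal cost at $t^*$. Reducing this equality modulo $K$ gives
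\[
\sum_{h\in z}3^h-\sum_{h\in x}3^h\equiv-t^*\pmod K .
\]
Hence $z\sd x$ is the set $D$ of positions of the nonzero digits $a_h$ of $-t^*$. This set does not depend on $x$, and we can compute it.

Set $t=t^*-\frac12$, and replace each $x\in W$ by $x\sd D$ if the latter has the same type and smaller cost. All members of $W$ are now optimal again, and we continue.

An optimal near-solution containing $k$ stays optimal as $t$ decreases. So each coordinate requires at most $N$ updates. Altogether there are $O(N^2)$ binary searches, each over numbers of polynomial length, and at the end $\lambda=0$.
\end{proof}

\section{Tropical matchgates are universal for planar optimization}\label{sec:hard}

Both hardness proofs use the following lemma. It is essentially the polyhedral characterization of valuated $\Delta$-matroids \cite{Rin}. We include a proof, whose last part follows Murota's argument for the local exchange theorem \cite{Mur06}.

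\begin{lem}\label{lem:pair}
Let $f$ be a gate whose finite sets have the same parity, and which is not a tropical matchgate. Then there is a rational linear function $q$ such that $f+q$ has exactly two minimizers $X,Y$, and $|X\sd Y|\ge4$.
\end{lem}

\begin{proof}
Take a violation $(X,Y,i)$ of (\ref{eq:exc}) with $D=X\sd Y$ as small as possible. Then $X$ and $Y$ are finite, and $|D|$ is even and at least $4$. Complementing coordinates, we may assume that $X=\emptyset$ and $Y=D$. Large linear costs exclude all sets that are not contained in $D$. We have
\begin{equation}\label{eq:viol}
f(\emptyset)+f(D)<f(\{i,j\})+f(D\setminus\{i,j\})\qquad\mbox{for all }j\in D\setminus\{i\}.
\end{equation}

If $\emptyset$ and $D$ are the only finite subsets of $D$, we make their costs equal by a linear term and are done.

Suppose that $|D|=4$. The even subsets form four complementary pairs $\{Z,D\setminus Z\}$, and the four vectors $1_Z-1_{D\setminus Z}$ are orthogonal. Up to a common constant, a linear function can therefore transfer any amount of cost between the two members of each pair, independently for the four pairs. By (\ref{eq:viol}), we can make $\emptyset$ and $D$ the only minimizers.

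Finally suppose that $|D|\ge6$, and that some $Z$ with $\emptyset\ne Z\subsetneq D$ is finite. We derive a contradiction, using exchanges on pairs at distance less than $|D|$.

An exchange on $(\emptyset,Z)$ gives a finite set $Z_2$ of size two. If $i\notin Z_2$, an exchange on $(Z_2,D)$ at $i$ gives a finite set of size four containing $i$. In either case there is a finite proper subset of $D$ containing $i$. An exchange between $D$ and this subset gives $k,l\ne i$ such that $D\setminus\{k,l\}$ is finite.

By (\ref{eq:viol}), we can add a linear cost to each $j\ne i$ so that
\[
f(\{i,j\})>f(\emptyset)\quad\mbox{and}\quad f(D\setminus\{i,j\})>f(D)\qquad\mbox{for all }j\in D\setminus\{i\}.
\]
Now choose $k,l\ne i$ so that $Y'=D\setminus\{k,l\}$ has least cost. An exchange on $(\emptyset,Y')$ at $i$ gives $j$ such that $Y''=Y'\setminus\{i,j\}$ satisfies $f(Y'')<f(Y')$. An exchange on $(D,Y'')$ at $i$ gives $m\in\{j,k,l\}$ with
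\[
f(D)+f(Y'')\ \ge\ f(D\setminus\{i,m\})+f(Y''\cup\{i,m\})\ >\ f(D)+f(Y').
\]
The last inequality uses the choice of $Y'$, since $Y''\cup\{i,m\}$ is $D$ with two elements other than $i$ removed. This contradicts $f(Y'')<f(Y')$.
\end{proof}

\subsection{Proof of theorem \ref{thm:max}}

\begin{proof}
Take $q,X,Y$ from lemma \ref{lem:pair}. Add $q$ to $f$ by binary even parity gates with linear costs, and attach a binary odd parity gate to each half-edge in $X$. Keep three half-edges of $X\sd Y$ as terminals, and leave the others dangling. This gadget attains its least cost exactly when its three terminals are equal.

Chains of these gadgets make any number of copies of a variable. With the ternary gate that is $0$ on singletons and $\infty$ elsewhere, they encode positive one-in-three satisfiability. The formula is satisfiable exactly when some solution attains the least cost in every gadget.
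\end{proof}

\subsection{Proof of theorem \ref{thm:planar}}

\begin{proof}
Case (1) is \cite{CCJK}. For case (2), we may assume that the incidence graph is connected. Around each constraint, draw an edge between each two consecutive arguments, and then erase the constraint nodes. We get a connected plane multigraph $Q$ on the variables, in which each constraint occupies its own face.

Up to complementation, the assignments correspond to the cuts of $Q$. These are the sets of edges that have even degree at every node of the dual graph. On the dual, place the gate $w\cdot d\gamma$ at the face of each constraint $w\cdot\gamma$. At every other face place an even parity gate, split into ternary ones if necessary. Multiplication by $w\ge0$ preserves (\ref{eq:exc}), so this is a tropical matchcircuit. Its solutions correspond to the assignments of finite cost, with the same costs. Theorem \ref{thm:alg} applies.

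Now suppose that neither (1) nor (2) holds. By theorem \ref{thm:known}(1), we may assume that $\Gamma$ is self-complementary. If each member of $\Gamma$ takes at most one finite value, we subtract these values and apply theorems \ref{thm:wenzel} and \ref{thm:known}(2). So assume that some member takes two finite values.

Each of the following additions to a language changes its planar problem only by a polynomial time reduction, as in \cite{FZ}.
\begin{itemize}
\item We may add the equality relation. An equality constraint is removed by merging its two variables.
\item We may add the function expressed by a planar gadget with its terminals in order on the outer face, minimizing over the other variables.
\item For a function $\gamma$ in the language, we may add the relation $\Opt(\gamma)$ of its minimizers. It is simulated by giving $\gamma$ a sufficiently large weight.
\end{itemize}
Binary constraints between consecutive arguments of a constraint can be drawn so that all the arguments stay on the outer face. We now obtain three functions in turn.

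\medskip
\noindent{\bf Disequality.} Since $\Gamma$ is not tractable, some $\gamma\in\Gamma$ is not minimized by the all-zero tuple. Choose a minimizer for which the set $D$ of changes between consecutive arguments is minimal under inclusion. Then $D\ne\emptyset$. To $\Opt(\gamma)$ add the equalities $s_i=s_{i+1}$ for $i\notin D$. Every remaining tuple has $ds=D$. For $i\in D$, the terminals $s_i,s_{i+1}$ therefore express disequality. We can now negate a variable, and prescribe whether any given index lies in $ds$.

\medskip
\noindent{\bf Linear costs.} Choose $\gamma\in\Gamma$ and finite sets $X,Y$ of $d\gamma$ with different costs, such that $|X\sd Y|$ is least. Prescribe that $ds$ agrees with $X$ outside $X\sd Y$. Only $X$ and $Y$ remain finite, since a third set would be closer to each of them and would differ in cost from at least one. For $i\in X\sd Y$, the terminals $s_i,s_{i+1}$ have one finite cost when equal and a different finite cost when unequal. Using negation and weights, we obtain $a\cdot[s\ne s']$ for every rational $a$, up to an additive constant.

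\medskip
\noindent{\bf Crossover.} Choose $\gamma\in\Gamma$ such that $d\gamma$ is not a tropical matchgate, and take $q,X,Y$ from lemma \ref{lem:pair}. Add $q(ds)$ to $\gamma(s)$ by the linear costs just constructed, and apply $\Opt$. The resulting relation consists of tuples $a,b$ with $da=X$ and $db=Y$, and their complements.

The cyclic string $a\oplus b$ changes value $|X\sd Y|\ge4$ times. Keep as terminals four positions, in cyclic order, at which it reads $0101$, and negate those at which $a$ is $1$. We obtain the relation
\[
\{0000,\ 0101,\ 1010,\ 1111\},
\]
which says that opposite terminals are equal.

\medskip
Given any instance of $\VCSP(\Gamma)$, draw its incidence graph with the prescribed order at each constraint and polynomially many crossings. Replace each crossing by the crossover, with a new variable on each new segment. This reduces $\VCSP(\Gamma)$, which is NP-hard, to planar $\VCSP(\Gamma)$.
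\end{proof}

\end{document}
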